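\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Spinc}{\operatorname{Spin}^c}

\title{Spheres in $\C P^2 \# \C P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homology class in $\C P^2 \# \C P^2$ is represented by a smoothly embedded sphere exactly when its square is at most $9$. In particular, the class $(3,2)$ is not represented by a sphere. The same method gives a knot that is not slice in $\C P^2 \# \C P^2$, and a sharp restriction, not implied by Donaldson's theorem, on the lens spaces that bound simply connected four-manifolds with $b_2 = 1$. The obstruction comes from a moduli space of $U(2)$ connections coupled to two spinors.
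\end{abstract}

\maketitle

\section{Introduction}

A class $(a,b) \in H_2(\C P^2 \# \C P^2)$ with $|a|,|b| \le 2$ is represented by a smoothly embedded sphere, built by tubing together lines and conics. So is $(3,0)$, since the second summand can be used to remove the node of a rational cubic. Up to symmetry these are exactly the classes of square at most $9$, which leads to

\begin{question}\label{motivating}
Does $\C P^2 \# \C P^2$ contain a smoothly embedded sphere of square greater than $9$?
\end{question}

Such a sphere cannot represent a divisible class, by the branched cover arguments of Rokhlin \cite{rokhlin} and Hsiang and Szczarba \cite{hs}. It cannot represent a characteristic class, by the restrictions on spin four-manifolds; see \cite{kmil,bryan}. For the remaining classes, of which $(3,2)$ is the smallest, no obstruction has been available, and all of them are represented by locally flat spheres \cite{lw}. Strle's adjunction inequality \cite{strle} applies in this manifold only to a pair of disjoint surfaces. See \cite{lawson,mmrs} for more on the history.

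Ballinger \cite{ballinger} constructed spheres of square $5n-1$ in $\#^n \C P^2$, and of square $5n$ when $4$ divides $n$, and proposed that these are the largest possible. He arrived at the problem by asking how small a simply connected, positive definite filling of a lens space can be. Lisca \cite{lisca} determined which lens spaces bound rational homology balls, Greene \cite{greene} determined which bound the trace of a surgery on a knot, and further results appear in \cite{amp,jpp}. The main obstruction in all of this work is the lattice embedding supplied by Donaldson's theorem. That obstruction says nothing about the complement of a hypothetical sphere in the class $(3,2)$, which would be a filling of $-L(13,1)$ with $b_2 = 1$.

The purpose of this paper is to give an obstruction that applies in these cases. Our first result answers Question~\ref{motivating}, and proves the case $n = 2$ of Ballinger's conjecture.

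\begin{theorem}\label{spheres}
A class $\alpha \in H_2(\C P^2 \# \C P^2)$ is represented by a smoothly embedded sphere if and only if $\alpha^2 \le 9$. If $\alpha$ is represented by an immersed sphere with $k$ positive double points and any number of negative ones, then $\alpha^2 \le 4k+10$.
\end{theorem}

A knot is slice in a closed four-manifold $X$ if it bounds a smoothly embedded disk, of any homology class, in $X - \mathring{B}^4$. Every knot is slice in $S^2 \times S^2$ and in $\C P^2 \# \overline{\C P^2}$ by Norman's trick \cite{norman}, and Yasuhara \cite{yasuhara} found a knot that is not slice in $\C P^2$. To our knowledge the following is the first such example for $\C P^2 \# \C P^2$.

\begin{theorem}\label{knot}
The left-handed $(2,29)$ torus knot is not slice in $\C P^2 \# \C P^2$.
\end{theorem}

The obstructions in both theorems hold for every smooth structure on $\C P^2 \# \C P^2$. For the third result, write $p/q = [a_1,\dots,a_m]^-$ with all $a_i \ge 2$, and orient $L(p,q)$ as the boundary of the positive definite linear plumbing with these weights.

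\begin{theorem}\label{lens}
If $L(p,q)$ bounds a smooth positive definite four-manifold with $H_1 = 0$ and $b_2 = 1$, then
$$\sum_{i=1}^m (a_i - 3) \ge -8.$$
\end{theorem}

Equality holds for the infinite family of such fillings constructed in \cite{ballinger}.

All three theorems are deduced from Theorem~\ref{canonical}, which finds an analogue of the canonical class of a complex surface in any smooth four-manifold with $H_1 = 0$ and $b_2^+ = 1$. The proof uses a circle action on a moduli space of nonabelian monopoles. This idea is due to Pidstrigach and Tyurin \cite{pt} and was developed by Okonek and Teleman \cite{ot} and Feehan and Leness \cite{fl}, all of whom use one spinor. We use two, so that the fixed points are \emph{pairs} of Seiberg--Witten monopoles. The corresponding vortex equations on a surface are studied in \cite{bdw}. Equations with several spinors generally have noncompact moduli spaces \cite{hw,taubesmulti}, but when the number of spinors equals the rank of the bundle, Taubes' large perturbation \cite{taubes} separates off a part on which the spinors are bounded.

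The method needs the Seiberg--Witten invariants to be nonzero, and gets this from wall crossing. For this reason it does not settle Ballinger's conjecture for $n \ge 3$.

\section{The central moduli space}\label{central}

In this section and the next, $Z$ is a closed, connected, oriented smooth four-manifold with $H_1(Z;\Z) = 0$ and $b_2^+(Z) = 1$. We identify $H_2(Z)$ with $H^2(Z)$, and $\Spinc$ structures with characteristic classes $K$. Put
$$d(K) = \tfrac18\left(K^2 - 2\chi(Z) - 3\sigma(Z)\right) = \tfrac18\left(K^2 - 9 + b_2^-(Z)\right).$$
Fix a metric and a nonzero self-dual harmonic form $\omega$.

Given a $\Spinc$ structure $\fs$ with a fixed $\Spinc$ connection, a Hermitian bundle $E$, and a section $\Phi$ of $S^+ \otimes E$, define $\mu(\Phi) \in \Lambda^+ \otimes \mathfrak{u}(E)$ by $\langle \mu(\Phi), \gamma\rangle = \langle \gamma \cdot \Phi, \Phi \rangle$, where the dot is Clifford multiplication. For a line bundle $E$, the equations
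\begin{equation}\label{sw}
F_A^+ = \mu(\phi) - i(t\omega + \eta), \qquad D_A \phi = 0
\end{equation}
are the Seiberg--Witten equations for $K = c_1(\fs) + 2c_1(E)$. If $t$ is large and $\eta$ is a generic self-dual form with $|\eta| \le 1$, their moduli space $M(K)$ is a closed oriented manifold of dimension $2d(K)$ in the space of irreducible configurations modulo gauge. Putting $A$ in Coulomb gauge and recording the line spanned by $\phi$ gives a homotopy equivalence from that space to $\C P^\infty$. The class of $M(K)$ in $H_{2d(K)}(\C P^\infty)$ is the integer $\SW(K)$. It depends on $\omega$ only through the component of the positive cone containing it. Call $K$ \emph{basic} if $\SW(K) \ne 0$.

\begin{theorem}\label{inequality}
Let $K_1$ and $K_2$ be basic classes, and let $\zeta \in H^2(Z;\Z)$. Suppose that there is no nonzero $\lambda \in H^2(Z;\Z)$ with $\lambda^2 + \lambda \cdot \zeta \ge 0$ for which $K_1 + 2\lambda$ and $K_2 - 2\lambda$ are both basic. Then
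$$d(K_1) + d(K_2) \le \tfrac12\, \zeta \cdot (K_1 - K_2).$$
\end{theorem}

For example, equality holds in $\C P^2$ for $(K_1,K_2,\zeta) = (3H,5H,-2H)$. The proof occupies the rest of this section. We build a space with a circle action whose fixed set is made of the products $M(K_1+2\lambda) \times M(K_2 - 2\lambda)$, and enlarge it until those with $\lambda \ne 0$ become null-homologous in the fixed set. Bubbling occurs, but it changes the space only in codimension four, and no gluing theory is needed.

Let $\fs_1$ and $\fs_2$ be the $\Spinc$ structures $K_1 - 2\zeta$ and $K_2$, with spinor bundles $S_1^\pm$ and $S_2^\pm$ and fixed connections. For $\ell \ge 0$, let $E_\ell$ be the rank two Hermitian bundle with $c_1 = \zeta$ and $c_2 = -\ell$. A \emph{configuration of level $\ell$} is a triple $c = (A,\Phi_1,\Phi_2)$ of class $L^8_1$, where $A$ is a unitary connection on $E_\ell$ and $\Phi_i$ is a section of $S_i^+ \otimes E_\ell$. The gauge group consists of all unitary automorphisms of class $L^8_2$. Write $\Phi = (\Phi_1,\Phi_2)$ and $\mu(\Phi) = \mu(\Phi_1) + \mu(\Phi_2)$, and put
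$$\cF(c) = \left(F_A^+ - \mu(\Phi) + i(t\omega + \eta),\ D_A \Phi_1,\ D_A\Phi_2\right).$$

Call $c$ \emph{nondegenerate} if the section $\Phi_1 \wedge \Phi_2$ of $S_1^+ \otimes S_2^+ \otimes \det E_\ell$ is not identically zero. The components of $\Phi$ then span $E_\ell$ over an open set, so $c$ has trivial stabilizer. The gauge classes of nondegenerate configurations of level $\ell$ form a Banach manifold $\cC_\ell$, over which $\cF$ is a Fredholm section of a bundle of $L^8$ spaces.

The circle acts by multiplying $\Phi_1$, and $\cF$ is equivariant. If $z \ne 1$ fixes a point of $\cC_\ell$, there is a parallel automorphism of $E_\ell$ that multiplies $\Phi_1$ by $z$ and fixes $\Phi_2$. Then $c$ is \emph{split}: the connection preserves a decomposition $E_\ell = L_1 \oplus L_2$, and $\Phi_i$ takes values in $L_i$. So the action is free away from the split configurations, which are fixed. A splitting has
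$$c_1(L_1) = \zeta + \lambda, \qquad c_1(L_2) = -\lambda, \qquad \ell = \lambda^2 + \lambda \cdot \zeta$$
for some $\lambda$, and we write $\cC^\lambda$ for the corresponding part of the fixed set. On split configurations, $\cF = 0$ is the pair of equations \eqref{sw} for $K_1 + 2\lambda$ and $K_2 - 2\lambda$.

The Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\|\nabla_A \Phi\|_2^2 + \int_Z \langle F_A^+, \mu(\Phi)\rangle \le \|D_A \Phi\|_2^2 + C\|\Phi\|_2^2.
\end{equation}
Since $\omega$ is closed, $\int \langle F_A^+, i\omega \rangle = -2\pi\, c_1(E) \cdot \omega$. Therefore, if $|\cF(c)| \le 1$ everywhere,
\begin{equation}\label{energy}
\|\nabla_A \Phi\|_2^2 + \tfrac12 \|F_A^+\|_2^2 \le C\left(1 + \|\Phi\|_2^2\right) + 2\pi t\, c_1(E) \cdot \omega.
\end{equation}
The constants do not depend on $t$, $\eta$ or the bundle $E$, and the same inequalities hold for solutions of \eqref{sw}.

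\begin{lemma}\label{abelian}
There is a constant $C_0$ such that, for $t \ge 1$ and $\fs \in \{\fs_1,\fs_2\}$, every solution of \eqref{sw} on any line bundle $E$ has $\|\phi\|_4^2 \le C_0 t$ and $c_1(E) \cdot \omega \ge -C_0$. In particular, $K \cdot \omega$ is bounded below on the set of basic classes.
\end{lemma}
\begin{proof}
In rank one, $|\mu(\phi)|$ is a constant multiple of $|\phi|^2$, so \eqref{weitz} gives $\|\phi\|_4^4 \le Ct\|\phi\|_2^2$. This proves the first bound, and the second then follows from \eqref{energy}.
\end{proof}

In rank two $\mu(\Phi)$ can vanish when $\Phi$ does not, and we have no such bound. Its place is taken by a gap in the possible values of $\|\Phi\|_4$.

\begin{lemma}\label{gap}
There is a constant $\Lambda > 2C_0$ such that, for all sufficiently large $t$, any configuration of any level with $|\cF(c)| \le 1$ and $\|\Phi\|_4^2 \le \Lambda t$ is nondegenerate and has $\|\Phi\|_4^2 < \Lambda t$.
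\end{lemma}
\begin{proof}
First consider the equation $\mu(\Phi) = i\omega$ at a point where $\omega \ne 0$. Split the spinors into the eigenspaces of Clifford multiplication by $i\omega$, so that $\Phi$ becomes a pair of $2 \times 2$ matrices $\alpha, \beta \colon \C^2 \to E$. The equation reads
$$\alpha\alpha^* - \beta\beta^* = \kappa|\omega| \cdot 1, \qquad \alpha\beta^* = 0$$
for a universal constant $\kappa > 0$. By the first equation $\alpha$ is invertible, so $\beta = 0$ and $\alpha$ is a multiple of a unitary matrix. Thus $|\Phi|^2 = 2\kappa|\omega|$ and $|\Phi_1 \wedge \Phi_2| = \kappa|\omega|$.

Now fix any $\Lambda$, take a sequence of configurations as in the statement with $t \to \infty$, and put $\hat\Phi = t^{-1/2}\Phi$. By \eqref{energy} we have $\|F_A^+\|_2 = O(t^{1/2})$, so $|\mu(\hat\Phi) - i\omega| \to 0$ in $L^2$. The zero set of $\omega$ has measure zero and $\hat\Phi$ is bounded in $L^4$. So, outside sets of arbitrarily small measure, $|\hat\Phi|$ and $|\omega|^{-1}$ are uniformly bounded. In this compact range of pointwise values, an approximate solution of $\mu = i\omega$ is close to an exact one. It follows that
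$$|\hat\Phi|^2 \to 2\kappa|\omega| \quad\text{and}\quad |\hat\Phi_1 \wedge \hat\Phi_2| \to \kappa|\omega|$$
in measure. The second limit gives nondegeneracy for large $t$. The first holds in $L^1$, since $|\hat\Phi|^2$ is bounded in $L^2$, so $\|\Phi\|_2^2 \le 3\kappa\|\omega\|_1 t$ for large $t$. Then \eqref{energy}, Kato's inequality and the embedding $L^2_1 \subset L^4$ give $\|\Phi\|_4^2 \le C_1 t$, where $C_1$ does not depend on $\Lambda$. Take $\Lambda > \max(C_1,2C_0)$.
\end{proof}

By Lemma~\ref{abelian}, a split solution has $|\lambda \cdot \omega|$ bounded independently of $t$. Since $\lambda^2 + \lambda\cdot\zeta \ge 0$ and $\omega^\perp$ is negative definite, this confines $\lambda$ to a finite set. We now fix $t$ so large that Lemma~\ref{gap} holds and that \eqref{sw} computes $\SW(K_1 + 2\lambda)$ and $\SW(K_2 - 2\lambda)$ for all $\lambda$ in this set, and we fix a generic $\eta$. The zero set of $\cF$ in $\cC^\lambda$ is then empty or is the transversely cut out product
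$$M_\lambda = M(K_1 + 2\lambda) \times M(K_2 - 2\lambda).$$

Next we need perturbations that behave well under bubbling. Let $G_A = (\nabla_A^*\nabla_A + 1)^{-1}$, acting on sections of $E_\ell$. For a smooth section $s$ of the dual of $S_1^+$ or of $S_2^+$, let $s\Phi$ be its contraction with the corresponding spinor, and put
$$\psi_s = G_A(s\Phi).$$
This is an $L^8_2$ section of $E_\ell$ that depends smoothly and gauge equivariantly on $c$. By Kato's inequality, $|G_A f|$ is bounded by the scalar resolvent applied to $|f|$. Hence
\begin{equation}\label{psibound}
\|\psi_s\|_\infty + \|\nabla_A \psi_s\|_2 \le C_s \|\Phi\|_4,
\end{equation}
with $C_s$ independent of $A$ and $\ell$.

\begin{lemma}\label{span}
If $c$ is nondegenerate, the sections $\psi_s$ span every fiber of $E_\ell$.
\end{lemma}
\begin{proof}
Suppose that a vector $e$ in the fiber at $x$ is orthogonal to every $\psi_s(x)$. The Green's function $g = G_A(\delta_x e)$ is an integrable section orthogonal to every $s\Phi$, so it vanishes on the open set where $\Phi_1 \wedge \Phi_2 \ne 0$. Away from $x$ it satisfies $\nabla_A^*\nabla_A g + g = 0$, and so $|\Delta g| \le C(|g| + |\nabla g|)$ in a local Coulomb gauge. Unique continuation \cite{aronszajn} gives $g = 0$, and therefore $e = 0$.
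\end{proof}

The \emph{observables} are the gauge invariant functions $\|\Phi\|_4^4$, $\|\Phi_1 \wedge \Phi_2\|_2^2$, and
$$\int_Z f\langle \psi_s, \psi_{s'}\rangle, \qquad \int_Z \langle \nabla_{A,Y}\psi_s, \psi_{s'}\rangle, \qquad \int_Z \langle s\Phi, \psi_{s'}\rangle,$$
together with their conjugates. Here the function $f$, the vector field $Y$ and the sections $s,s'$ run over countable dense sets. Each observable has weight $0$ or $\pm 1$ under the circle action. By Lemma~\ref{span}, the three families of integrals determine in turn the Hermitian bundle, the connection and the spinors of a nondegenerate configuration. So the observables separate the points of $\cC = \bigsqcup_\ell \cC_\ell$, and they define a separable metrizable topology on $\cC$, which we call the \emph{weak topology}.

Let $\cP$ be the real vector space spanned by the perturbations
$$\left(\gamma \otimes \psi_s\psi_{s'}^* - \bar\gamma \otimes \psi_{s'}\psi_s^*,\ 0,\ 0\right), \qquad (0,\ \vartheta_1 \otimes \psi_s,\ 0), \qquad (0,\ 0,\ \vartheta_2 \otimes \psi_s),$$
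where $\gamma$ is a smooth complex self-dual form and $\vartheta_i$ is a smooth section of $S_i^-$. These are defined at all levels and have compact derivatives. The circle acts on $\cP$ by $(zP)(c) = z \cdot P(z^{-1}c)$, making it a sum of trivial representations and copies of the standard representation $\C$. By Lemma~\ref{span}, at each $c \in \cC$ the values $P(c)$ are dense in the target of $\cF$.

Let $V = V_0 \oplus V_1$ be a finite-dimensional subrepresentation of $\cP$, with $V_0$ trivial and $V_1 \cong \C^k$. Consider the equation $\cF(c) = v(c)$ for $(c,v) \in \cC \times V$. Let $F_\lambda$ be the set of its solutions in $\cC^\lambda \times V_0$ at which it is transverse as an equation for split configurations. For $\lambda = 0$, we require in addition that it be transverse on $\cC_0 \times V$. Each $F_\lambda$ is a finite-dimensional manifold, oriented by the determinant lines of the two Seiberg--Witten operators.

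\begin{lemma}\label{thicken}
We can choose $V$ so that $M_0 \subset F_0$, and so that $M_\lambda$ is null-homologous in $F_\lambda$ for every $\lambda \ne 0$.
\end{lemma}
\begin{proof}
The first condition is met by choosing $V_1$ to span the cokernels of $d\cF$ along the compact set $M_0$. Both conditions persist when $V$ is enlarged, so it remains to treat a single $\lambda \ne 0$.

By the hypothesis of Theorem~\ref{inequality}, one factor of $M_\lambda$ bounds a chain in its space of irreducible configurations. Take the product of this chain with the other factor. The result lies in $\cC^\lambda$, because a nonzero harmonic spinor vanishes on no open set. Choose finitely many $s$ such that the $\psi_s$ span $L_1 \oplus L_2$ at every configuration in a neighborhood $\mathcal{O} \subset \cC^\lambda$ of this chain.

Let $\cV$ be the Banach space of $L^8$ coefficients $\gamma, \vartheta_1, \vartheta_2$ for the invariant perturbations built from these $\psi_s$. For $c \in \mathcal{O}$, evaluation maps $\cV$ onto the target of the split equations. It has a right inverse that is continuous in $c$, obtained by dividing by $\sum |\psi_s|^2$ on each $L_i$. Therefore
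$$\cU = \{(c,v) \in \mathcal{O} \times \cV : \cF(c) = v(c)\}$$
is a Banach manifold, the projection $\Pi \colon \cU \to \cV$ is Fredholm, and $M_\lambda = \Pi^{-1}(0)$ bounds a chain in $\cU$. Let $B$ be the support of that chain.

Choose a finite-dimensional space $V'$ of smooth coefficients to which $\Pi$ is transverse on a neighborhood $\cU'$ of $B$, so that $\bar\Pi \colon \cU' \to \cV/V'$ is a submersion. Integrating a locally Lipschitz right inverse of $d\bar\Pi$ gives, for some $\epsilon > 0$, a continuous map $\rho(b,y) \in \cU'$, defined for $b \in B$ and $\|y\| < \epsilon$, with $\rho(b,0) = b$ and $\bar\Pi(\rho(b,y)) = \bar\Pi(b) + y$. Using a partition of unity, approximate $\bar\Pi|_B$ within $\epsilon$ by a map $g$ that vanishes on $M_\lambda$ and takes values in $V''/V'$, for some finite-dimensional space $V'' \supset V'$ of smooth coefficients. If $V_0$ contains the perturbations given by $V''$, then $b \mapsto \rho(b, g(b) - \bar\Pi(b))$ carries $B$ into $F_\lambda$ and fixes $M_\lambda$.
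\end{proof}

Fix such a $V$, and from now on count the linear coordinates of $V_1$ among the observables. One more perturbation will make the free part transverse. If $o$ is an observable of weight one, $\chi$ is a smooth function with compact support in $(0,\infty)$, and $P \in \cP$, then
$$(c,v) \longmapsto \chi(|o|)\left(\tfrac{o}{|o|}P\right)(c)$$
is equivariant and vanishes near the fixed set. At any point that is not fixed, some observable of weight one is nonzero. So there is a sequence $R_1,R_2,\dots$ of these perturbations whose values have dense span at every such point.

Form the Banach space of sums $R = \sum r_n R_n$ with $\sum w_n|r_n| < \infty$. Choose the weights $w_n$ to grow so fast that the sums converge with all derivatives on $L^8_1$-bounded sets at each level, and converge uniformly in $C^0$, over all levels at once, on sets where $\|\Phi\|_4$ is bounded. The latter is possible by \eqref{psibound}. By the Sard--Smale theorem we can choose $R$ so that
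\begin{equation}\label{main}
\cF(c) = v(c) + R(c,v)
\end{equation}
is transverse at all points of $\cC \times V$ that are not fixed, and so that $|R| \le 1$ whenever $\|\Phi\|_4^2 \le \Lambda t$. Both $R$ and its derivative vanish on the fixed set, so the $F_\lambda$ are unaffected.

Finally, identify each $\det E_\ell$ with a fixed line bundle. Putting $\det A$ in Coulomb gauge makes $\Phi_1 \wedge \Phi_2$ well defined up to a constant phase. This gives a circle-invariant map $\pi$ from $\cC$ to the projectivization of a fixed $L^2$ space.

\begin{lemma}\label{compact}
Let $(c_n,v_n)$ be solutions of \eqref{main} with $\|\Phi\|_4$ and $|v_n|$ bounded. After passing to a subsequence, the $c_n$ have a common level $\ell$, and there is a possibly degenerate solution $(c,v)$ of level $\ell' \ge \ell$ such that $v_n \to v$ and all observables converge. Moreover:
\begin{enumerate}
\item if $\ell' = \ell$, then $c_n \to c$ in $L^8_1$ up to gauge;
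\item if $c$ is nondegenerate, then $\pi(c_n) \to \pi(c)$;
\item if the $c_n$ are split, they can be taken to have a common $\lambda$ and to converge in $L^8_1$ as split configurations.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{psibound}, $\cF(c_n)$ is uniformly bounded. Hence $|D_A\Phi| \le C$ and $\langle F_A^+, \mu(\Phi) \rangle \ge -C|\Phi|^2$ pointwise. Apply \eqref{weitz} to $|\Phi|^{j-1}\Phi$ for $j \ge 2$. Writing $I$ for the $L^2$ norm of $|\Phi|^{j-1}d|\Phi|$ and using Kato's inequality, we get
$$j^2 I^2 \le \left((j-1)I + C\big\||\Phi|^{j-1}\big\|_2\right)^2 + C\big\||\Phi|^j\big\|_2^2.$$
So $I \le C(1 + \||\Phi|^j\|_2)$, and the Sobolev inequality gives $\||\Phi|^j\|_4 \le Cj(1 + \||\Phi|^j\|_2)$. Iterating over $j = 2,4,8,\dots$ bounds $\Phi$ uniformly, and therefore also $F_A^+$. The Chern--Weil formula
\begin{equation}\label{cw}
\|F_A^-\|_2^2 - \|F_A^+\|_2^2 = -8\pi^2\left(\ell + \tfrac12\zeta^2\right)
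\end{equation}
now bounds both $\ell$ and $\|F_A\|_2$.

We apply Uhlenbeck's theorems, as in \cite[Section 4.4]{dk}. On a ball where $\|F_A\|_2$ is small there is a Coulomb gauge \cite{uhl1}, and in this gauge the bound on $F_A^+$ gives an interior $L^8_1$ bound on $A$. The Dirac equation then gives the same for $\Phi$. So, up to gauge, a subsequence converges weakly in $L^8_{1,\mathrm{loc}}$ outside a finite set $\Gamma$, at each point of which a definite amount of curvature concentrates. The limiting connection has $L^2$ curvature, so it extends across $\Gamma$ in a Coulomb gauge \cite{uhl2}, where it is $L^8_1$ because $F^+$ is bounded. The extended bundle has $c_1 = \zeta$, and we write $c_2 = -\ell'$. The limiting spinors and their Dirac derivatives are bounded, so they extend in $L^8_1$ as well. This defines $c$.

By \eqref{psibound} and local elliptic estimates, a subsequence of $\psi_s(c_n)$ converges in $C^1_{\mathrm{loc}}(Z - \Gamma)$ to a bounded solution of $(\nabla_A^*\nabla_A + 1)\psi = s\Phi$ with $L^2$ derivative. A finite set has zero capacity, so the limit is $\psi_s(c)$. The uniform bounds prevent any concentration at $\Gamma$ in the integrals defining the observables. Hence the observables converge, and $(c,v)$ solves \eqref{main}.

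It also follows that $\|F^+_{A_n}\|_2 \to \|F_A^+\|_2$. Then \eqref{cw} shows that $\ell' \ge \ell$, with equality only if $\Gamma$ is empty. In that case the convergence is uniform, and the elliptic estimate improves it to $L^8_1$. This proves (1).

For (2), Hodge theory bounds the connections $\det A_n$ in $L^8_1$ in a global Coulomb gauge. Any limit has the same curvature as $\det A$, so equals it. The determinants of the gauge transformations used above therefore converge to a constant along a subsequence, and $\Phi_1 \wedge \Phi_2$ converges in $L^2$ up to phase. For (3), the bound on $F_A^+$ leaves finitely many $\lambda$, and Hodge theory applies to $L_1$ and $L_2$ separately.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inequality}]
Put $d = d(K_1) + d(K_2)$ and $\nu = d - \frac12\zeta\cdot(K_1 - K_2)$, and suppose that $\nu \ge 1$.

The anti-self-duality operator on $\mathfrak{u}(E_\ell)$ has real index $-2\zeta^2 - 8\ell - 8$. The Dirac operator for a class $K$ has complex index $d(K) + 1$. At level zero our two Dirac operators contribute the four classes $K_1$, $K_1 - 2\zeta$, $K_2$ and $K_2 + 2\zeta$, so at level $\ell$ their complex indices add up to $d + \nu + \zeta^2 + 4 + 2\ell$. Thus \eqref{main} has index $D - 4\ell$ at level $\ell$, where
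$$D = 2d + 2\nu + \dim V.$$

Give the set of nondegenerate solutions of \eqref{main} the weak topology. By Lemma~\ref{compact} it is locally compact, $\pi$ is continuous on it, and the solutions of level zero form an open subset carrying its usual topology. The fixed set is the topological disjoint union of its parts in the various $\cC^\lambda \times V_0$, again with their usual topologies. Let $\cN$ be the open subset obtained by deleting two closed sets: the fixed points not in $F = \bigsqcup F_\lambda$, and the points with $v = 0$ and $\|\Phi\|_4^2 \ge \Lambda t$. The fixed set of $\cN$ is $F$, and by Lemmas~\ref{gap} and~\ref{compact}, the zero set of $v \colon \cN \to V$ is compact.

We use rational \v{C}ech cohomology with compact supports. For a space $Y$ with a circle action, write $H^*_{S^1}(Y) = H^*_c((Y \times S^{2N+1})/S^1)$ for a large fixed $N$, and let $y$ be the generator of $H^2(\C P^N)$.

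The quotient $Q = (\cN - F)/S^1$ has an open subset $Q_0$, the part of level zero, which is a manifold of dimension $D-1$. It is orientable, since the determinant line is trivial over all of $\cC_0$: this is Donaldson's theorem \cite{donaldson} for the anti-self-duality operator, and the Dirac operators are complex. Fix such a trivialization. The complement $Q - Q_0$ is a countable union of compact subsets of manifolds of dimension at most $D - 5$, so its covering dimension is at most $D-5$. Therefore integration over $Q_0$ defines a map
$$\textstyle\int \colon H^{D-1}_{S^1}(\cN - F) = H_c^{D-1}(Q) = H_c^{D-1}(Q_0) \longrightarrow \Q.$$

Since $v^{-1}(0)$ is compact, the equivariant Thom class of $V$ pulls back to a class $\tau \in H^{\dim V}_{S^1}(\cN)$. Let $u$ be the pullback of the hyperplane class by $\pi$, and put
$$\Theta = \tau\, u^d\, y^{\nu - 1} \in H^{D-2}_{S^1}(\cN).$$
If $\delta \colon H^{D-2}_{S^1}(F) \to H^{D-1}_{S^1}(\cN - F)$ is the connecting map, then $\delta(\Theta|_F) = 0$ by exactness.

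On $F_\lambda$ the map $v$ takes values in $V_0$, and has $M_\lambda$ as a regular fiber. So $\tau|_{F_\lambda}$ is $\pm y^k$ times the compactly supported Poincar\'e dual of $M_\lambda$, and this vanishes for $\lambda \ne 0$ by Lemma~\ref{thicken}.

Near $F_0$, the space $\cN$ is a smooth manifold of dimension $D$. The circle action makes the normal bundle of $F_0$ a complex bundle of rank $\nu + k$. The orientation of $\cN$ agrees with the product of the Seiberg--Witten orientation and the complex orientation up to one overall sign, because both are defined over the connected space $\cC^0$. By Stokes' theorem, $\int \delta(\Theta|_F)$ is, up to sign, the integral of $\Theta$ over the projectivized normal bundle of $F_0$. The factor $y^{\nu + k - 1}$ integrates to $\pm 1$ along the fibers. On $M_0$ the map $\pi$ sends a pair of monopoles to $[\phi_1 \otimes \phi_2]$, so $u$ restricts to the sum of the hyperplane classes $u_1,u_2$ of the two factors. Hence
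$$0 = \int \delta(\Theta|_F) = \pm\int_{M_0} (u_1 + u_2)^d = \pm\binom{d}{d(K_1)}\SW(K_1)\SW(K_2),$$
which is impossible because $K_1$ and $K_2$ are basic.
\end{proof}

\section{A canonical class}

For $h \in H^2(Z;\R)$ with $h^2 > 0$, let $U_h$ be the real span of the integral classes of square $-1$ that are orthogonal to $h$.

\begin{theorem}\label{canonical}
For every such $h$ there is a characteristic class $K$ with $K^2 = 9 - b_2^-(Z)$ such that
$$|K \cdot S| \le -S^2 - 2$$
for every class $S \in h^\perp - U_h$ that is represented by a smoothly embedded sphere.
\end{theorem}
\begin{proof}
Choose the sign of $\omega$ so that $\omega \cdot h > 0$. If $d(K) \ge 0$, the invariants of $K$ in the two chambers differ by $\pm 1$ \cite{km,liliu}, and conjugation exchanges the chambers. So $K$ or $-K$ is basic, and in particular basic classes exist.

Only finitely many basic classes have $K \cdot h$ below any given bound. Indeed, $K^2$ is bounded below on basic classes, and so is $K \cdot \omega$ by Lemma~\ref{abelian}. An infinite sequence would therefore have a limiting direction $x \ne 0$ with $x^2 \ge 0$, $x \cdot \omega \ge 0$ and $x \cdot h \le 0$, which cannot happen when $b_2^+ = 1$. Let $\cB$ be the finite, nonempty set of basic classes that minimize $K \cdot h$.

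Let $K \in \cB$, and apply Theorem~\ref{inequality} with $K_1 = K_2 = K$ and $\zeta = 0$. A nonzero $\lambda$ with $\lambda^2 \ge 0$ has $\lambda \cdot h \ne 0$, so one of $K \pm 2\lambda$ is not basic, and the hypothesis holds. We conclude that $d(K) = 0$, which is the stated formula for $K^2$. It follows that $\cB$ lies on a round sphere in a translate of the negative definite space $h^\perp$, so each of its points is a vertex of its convex hull.

Let $K_1$ and $K_2$ be the ends of an edge of this convex hull, and write $K_1 - K_2 = 2j\xi$ with $j \ge 1$ and $\xi$ primitive. Choose $\zeta$ with $\zeta \cdot \xi = -1$. The conclusion of Theorem~\ref{inequality} is then false, so there is a nonzero $\lambda$ with $\lambda^2 + \lambda\cdot\zeta \ge 0$ such that $K_1 + 2\lambda$ and $K_2 - 2\lambda$ are basic. These two classes lie in $\cB$ and their midpoint is on the edge, so $\lambda = -j\xi$. Thus $j^2\xi^2 + j \ge 0$, and $\xi^2 = -1$. Every edge is therefore parallel to $U_h$, and $\cB \subset K + U_h$.

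Now let $S \in h^\perp$ be a nonzero class represented by a sphere, oriented so that $K \cdot S \ge 0$, and suppose that the inequality fails. By parity, $K \cdot S \ge -S^2$. If $S^2 = -2$, reflection in $S$ is induced by a diffeomorphism fixing $h$, so $K + (K \cdot S)S \in \cB$ and $S \in U_h$. In general we use the relation of Fintushel and Stern \cite{fs}: if $K$ is basic and $S$ is an embedded sphere with $K \cdot S \ge -S^2 > 0$, then $K + 2S$ is basic. (This is proved by stretching along the lens space around $S$, which computes both invariants from the same moduli space on the complement. When $b_2^+ = 1$, one uses a perturbation supported in the complement and lying in the given chamber for both classes.) So $K + 2S \in \cB$, and again $S \in U_h$.
\end{proof}

\section{Chains of spheres: lens spaces that bound with $b_2 = 1$}

Let $P$ be the positive definite plumbing with weights $a_1,\dots,a_m$, and let $Q$ be its intersection matrix, with off-diagonal entries $-1$.

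\begin{prop}\label{equation}
Suppose that $L(p,q) = \partial P$ bounds a smooth positive definite $W$ with $H_1(W) = 0$ and $b_2(W) = 1$. Then there are integers $k, c_1,\dots,c_m$ with $c_i \equiv a_i \pmod 2$ and $|c_i| \le a_i - 2$ such that
$$\frac{k^2}{p} = 9 - m + c^T Q^{-1} c.$$
\end{prop}
\begin{proof}
Let $Z = W \cup \overline{P}$, and let $h$ generate $H_2(W)$, so that $h^2 = p$. The quotient $H_2(Z)/H_2(\overline{P}) = H^2(W)$ is torsion-free, so $H_2(\overline{P})$ contains every integral class orthogonal to $h$. For a nonzero integer vector $x$,
$$x^TQx = x_1^2 + x_m^2 + \sum (x_i - x_{i+1})^2 + \sum (a_i - 2)x_i^2 \ge 2,$$
so $U_h = 0$. Take $K$ from Theorem~\ref{canonical}, put $k = K \cdot h$, and let the $c_i$ be the values of $K$ on the spheres of the plumbing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lens}]
Let $z$ be the vector with entries $a_i - 2$. Then $z = Q\mathbf{1} - \delta_1 - \delta_m$, where $\mathbf{1} = (1,\dots,1)$ and the $\delta_i$ are the standard basis vectors. The entries of $Q^{-1}$ are positive, so
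$$m - 9 \le c^TQ^{-1}c \le z^TQ^{-1}z = \sum (a_i - 2) - (\delta_1 + \delta_m)^TQ^{-1}z.$$
If $z \ne 0$, this gives $\sum (a_i - 3) > -9$. If $z = 0$, it gives $m \le 9$. When $z = 0$ and $m = 9$ we have $K = 0$, so $Z$ is spin with signature $-8$, contrary to Rokhlin's theorem.
\end{proof}

The result can be restated in terms of the configurations studied in \cite{ballinger}.

\begin{cor}\label{chains}
Let $\Sigma_1,\dots,\Sigma_{n-1}$ be a linear plumbing of spheres in $\#^n \C P^2$, each of square at least $2$, whose complement has $H_1 = 0$. Then $\sum \Sigma_i^2 \le 3n+3$. Consequently, smoothing the intersections gives a sphere of square at most $5n-1$.
\end{cor}
\begin{proof}
The boundary of the complement is the lens space whose weights $a_j$ are dual to the $\Sigma_i^2$, and dual weights satisfy $\sum (a_j - 3) + \sum(\Sigma_i^2 - 3) = -2$ \cite{lisca}. Now apply Theorem~\ref{lens}. Each of the $n-2$ smoothings adds at most $2$ to the square.
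\end{proof}

The chains $(2,\dots,2,6,2,\dots,2,5,n)$ of \cite[Section 3]{ballinger} have total weight $3n+3$, and infinitely many of them have simply connected complement. So Theorem~\ref{lens} and Corollary~\ref{chains} are sharp.

Theorem~\ref{lens} also shows that the smallest simply connected, positive definite filling of $-L(13,1) = L(13,12)$ has $b_2 = 2$. One such filling is the complement of the connected sum of a conic with the sphere of class $(3,0)$ from the introduction. The meridian of this sphere has order dividing both $2$ and $3$, so the complement is simply connected.

\section{Single spheres: classes and knots in $\C P^2 \# \C P^2$}

Let $X$ be any closed smooth positive definite four-manifold with $H_1 = 0$ and $b_2 = 2$, and let $\alpha \in H_2(X)$. Suppose that $r = \alpha^2 - 4k \ge 2$, and form the connected sum of $X$ with copies of $\overline{\C P^2}$ having generators
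$$e_1,\dots,e_k, \qquad e_1',\dots,e'_{k'}, \qquad f_1,\dots,f_{r-1}.$$
In both proofs below, the class $\Sigma = \alpha - 2\sum e_i - \sum f_j$, which has square $1$, is represented by an embedded sphere. Blowing it down gives a manifold $Z$ with
$$H_1(Z) = 0, \qquad H_2(Z) = \Sigma^\perp, \qquad b_2^+(Z) = 1, \qquad b_2^-(Z) = k + k' + r - 1.$$
A sphere meeting $\Sigma$ transversely in at most one point gives an embedded sphere in $Z$, whose class is the orthogonal projection of the original one. Let $h \in H_2(X)$ be a nonzero class orthogonal to $\alpha$.

\begin{lemma}\label{noexceptional}
If $r \ge 10$, or if $\alpha^2 > 25$ and $r \ne 4$, then $U_h$ is spanned by the $e_i'$.
\end{lemma}
\begin{proof}
A class of square $-1$ orthogonal to $h$ and $\Sigma$ has the form $\theta\alpha - \sum x_ie_i - \sum x_i'e_i' - \sum y_jf_j$ with $\theta\alpha$ integral. Setting $y_r = 0$, the conditions on it become
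$$\theta\alpha^2 = 2\sum x_i + \sum y_j, \qquad \sum (x_i - 2\theta)^2 + \sum (x_i')^2 + \sum_{j=1}^r (y_j - \theta)^2 = 1.$$
If $\theta$ is an integer, exactly one term in the second equation is nonzero, and the first equation shows that it is some $x_i'$. Then $\theta = y_r = 0$, and the class is $\pm e_i'$.

Suppose that $\theta$ is not an integer. The equations are unchanged by negating all the variables, or by adding $1$ to $\theta$ and to each $y_j$ while adding $2$ to each $x_i$. So we may assume that $0 < \theta \le \frac12$, and then $r\theta^2 \le 1$. If $\theta = \frac12$, then $\alpha$ is even, so $4$ divides $r$ and $r = 4$. Otherwise, write $\alpha = m\alpha_0$ with $\alpha_0$ primitive and $\theta = l/m$. Expanding the second equation gives
$$1 \ge \sum x_i^2 + \sum y_j^2 - \theta^2\alpha^2 \ge \tfrac12\theta\alpha^2 - \theta^2\alpha^2 = \tfrac12\, l(m - 2l)\,\alpha_0^2.$$
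So $(l,m,\alpha_0^2)$ is one of $(1,3,1)$, $(1,3,2)$, $(2,5,1)$ and $(1,4,1)$, and $\alpha^2 \le 25$. In the first three cases $r \le \theta^{-2} \le 9$. In the last case equality holds above, so all $y_j$ vanish and two of the $x_i$ equal $1$. Then $k \ge 2$ and $r \le 8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spheres}]
Suppose that $\alpha$ is represented by an immersed sphere with $k$ positive and $k'$ negative double points, and that $r = \alpha^2 - 4k \ge 10$. Blowing up all the double points and $r-1$ other points produces an embedded sphere $\Sigma$ as above. It meets each exceptional sphere $f_j$ once, each $e_i$ twice positively, and each $e_i'$ twice with opposite signs.

The classes $f_j - \Sigma$ are represented by spheres of square $-2$ in $Z$. By tubing along arcs in $\Sigma$, the classes $e_i - f_1 - f_2$ and $e_i' + f_1 - f_2$ are represented by spheres of square $-3$. None of these lies in $U_h$, by Lemma~\ref{noexceptional}. So the class $K \in \Sigma^\perp$ of Theorem~\ref{canonical} has $K \cdot f_j = 0$, $K \cdot e_i = \pm 1$ and $K \cdot e_i' = \pm 1$. If $K_X$ is its component in $H_2(X)$, then $K_X^2 - k - k' = 9 - b_2^-(Z)$, that is,
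\begin{equation}\label{ten}
K_X^2 = 10 - r.
\end{equation}
Since $X$ is positive definite, $r = 10$. This proves that $\alpha^2 \le 4k + 10$.

For an embedded sphere, $r = 10$ would give $K = 0$, so that $Z$ would be spin with signature $-8$. Hence $\alpha^2 \le 9$. Spheres in the remaining classes were described in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{knot}]
Suppose that the knot bounds a disk in $X - \mathring{B}^4$. Coning it off gives a sphere in $X$, in some class $\alpha$, with one singular point modeled on the complex curve $y^2 = x^{29}$.

Replacing the cone by the M\"obius band that the knot bounds gives an embedded $\R P^2$ with normal Euler number $\alpha^2 - 58$. By a theorem of Levine, Ruberman and Strle \cite[Section 10]{lrs}, an $\R P^2$ in a closed positive definite four-manifold with $H_1 = 0$ has normal Euler number at least $-2$. So $\alpha^2 \ge 56$. None of $56$, $57$ and $60$ is a sum of two squares, so $r = \alpha^2 - 56$ is at least $2$ and is not $4$.

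Resolve the singularity by blowing up $k = 14$ times. The proper transform is smooth and is tangent to the last exceptional curve. Blow up the point of tangency, calling the new class $f_1$, and then $r-2$ other points. This gives a sphere $\Sigma$ as above with $k' = 0$, and $U_h = 0$ by Lemma~\ref{noexceptional}. The exceptional curves give spheres in $Z$ in the classes $e_i - e_{i+1}$ and $f_j - \Sigma$, of square $-2$, and in the class $e_{14} - f_1 - \Sigma$, of square $-3$.

The class $K$ of Theorem~\ref{canonical} therefore has $K \cdot f_j = 0$, and takes the same value $\pm 1$ on all of the $e_i$. So \eqref{ten} holds again, and $K \cdot \Sigma = 0$ gives $K_X \cdot \alpha = \pm 28$. By the Cauchy--Schwarz inequality,
$$28^2 \le \alpha^2 K_X^2 = \alpha^2(66 - \alpha^2) \le 58 \cdot 8,$$
which is false.
\end{proof}

For a sphere of square $p$ in $\#^n \C P^2$, the manifold $Z$ constructed in this section has $b_2^+ = n-1$ and $2\chi + 3\sigma = 5n - p$, and its $(-2)$-spheres span a maximal negative definite subspace. A class of square $2\chi + 3\sigma$ orthogonal to these spheres would give $p \le 5n$, which accounts for the constant in Ballinger's conjecture. When $n \ge 3$, however, $Z$ may have no basic classes, and we do not know how to produce such a class.

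\begin{thebibliography}{99}

\bibitem{amp}
Paolo Aceto, Duncan McCoy, and JungHwan Park, \emph{Definite fillings of lens spaces}, arXiv:2208.02586.

\bibitem{aronszajn}
Nachman Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{ballinger}
William Ballinger, \emph{Configurations of spheres in $\#^n \C P^2$}, arXiv:2209.12851.

\bibitem{bdw}
Aaron Bertram, Georgios Daskalopoulos, and Richard Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. \textbf{9} (1996), 529--571.

\bibitem{bryan}
Jim Bryan, \emph{Seiberg--Witten theory and $\Z/2^p$ actions on spin $4$-manifolds}, Math. Res. Lett. \textbf{5} (1998), 165--183.

\bibitem{donaldson}
Simon Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

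\bibitem{dk}
Simon Donaldson and Peter Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{fl}
Paul Feehan and Thomas Leness, \emph{$PU(2)$ monopoles. I: Regularity, Uhlenbeck compactness, and transversality}, J. Differential Geom. \textbf{49} (1998), 265--410.

\bibitem{fs}
Ronald Fintushel and Ronald Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995), 145--157.

\bibitem{greene}
Joshua Greene, \emph{The lens space realization problem}, Ann. of Math. \textbf{177} (2013), 449--511.

\bibitem{hw}
Andriy Haydys and Thomas Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. \textbf{25} (2015), 1799--1821.

\bibitem{hs}
Wu-Chung Hsiang and Robert Szczarba, \emph{On embedding surfaces in four-manifolds}, Proc. Sympos. Pure Math., vol.~22, Amer. Math. Soc., 1971, 97--103.

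\bibitem{jpp}
Woohyeok Jo, Jongil Park, and Kyungbae Park, \emph{On lens spaces bounding smooth $4$-manifolds with $b_2 = 1$}, arXiv:2410.22719.

\bibitem{kmil}
Michel Kervaire and John Milnor, \emph{On $2$-spheres in $4$-manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{47} (1961), 1651--1657.

\bibitem{km}
Peter Kronheimer and Tomasz Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. \textbf{1} (1994), 797--808.

\bibitem{lawson}
Terry Lawson, \emph{The minimal genus problem}, Exposition. Math. \textbf{15} (1997), 385--431.

\bibitem{lw}
Ronnie Lee and Dariusz Wilczy\'nski, \emph{Locally flat $2$-spheres in simply connected $4$-manifolds}, Comment. Math. Helv. \textbf{65} (1990), 388--412.

\bibitem{lrs}
Adam Levine, Daniel Ruberman, and Sa\v{s}o Strle, \emph{Nonorientable surfaces in homology cobordisms}, Geom. Topol. \textbf{19} (2015), 439--494.

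\bibitem{liliu}
Tian-Jun Li and Ai-Ko Liu, \emph{General wall crossing formula}, Math. Res. Lett. \textbf{2} (1995), 797--810.

\bibitem{lisca}
Paolo Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. \textbf{11} (2007), 429--472.

\bibitem{mmrs}
Marco Marengon, Allison Miller, Arunima Ray, and Andr\'as Stipsicz, \emph{A note on surfaces in $\C P^2$ and $\C P^2 \# \C P^2$}, Proc. Amer. Math. Soc. Ser. B \textbf{11} (2024), 187--199.

\bibitem{norman}
R.~A. Norman, \emph{Dehn's lemma for certain $4$-manifolds}, Invent. Math. \textbf{7} (1969), 143--147.

\bibitem{ot}
Christian Okonek and Andrei Teleman, \emph{Quaternionic monopoles}, Comm. Math. Phys. \textbf{180} (1996), 363--388.

\bibitem{pt}
Victor Pidstrigach and Andrei Tyurin, \emph{Localisation of Donaldson invariants along the Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem{rokhlin}
Vladimir Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971), 39--48.

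\bibitem{strle}
Sa\v{s}o Strle, \emph{Bounds on genus and geometric intersections from cylindrical end moduli spaces}, J. Differential Geom. \textbf{65} (2003), 469--511.

\bibitem{taubes}
Clifford Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{taubesmulti}
Clifford Taubes, \emph{On the behavior of sequences of solutions to $U(1)$ Seiberg--Witten systems in dimension $4$}, arXiv:1610.07163.

\bibitem{uhl1}
Karen Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{uhl2}
Karen Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. \textbf{101} (1985), 449--457.

\bibitem{yasuhara}
Akira Yasuhara, \emph{$(2,15)$-torus knot is not slice in $\C P^2$}, Proc. Japan Acad. Ser. A \textbf{67} (1991), 353--355.

\end{thebibliography}

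\end{document}
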